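# Quantum Fluctuations of Vortex Lattices: the Exact Energy beyond Bogoliubov Theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how interactions between quasiparticles change the ground-state energy of a rapidly rotating Bose gas in the lowest Landau level. We prove that in the thermodynamic limit the exact energy has an expansion through second order in the inverse filling factor, and that the second-order coefficient is the two-loop energy of the triangular vortex lattice. The upper bound comes from a non-Gaussian variational state. The matching lower bound assumes neither a condensate nor crystalline order, and uses no pinning. The proof relies on the recent sharp Fourier certificate for the triangular lattice.

## I. Introduction

A Bose gas rotating close to its trap frequency is confined to the lowest Landau level (LLL). Its ground state is then controlled by the filling factor $\nu=N/N_{\rm v}$, the number of bosons per vortex [2,3]. At large $\nu$ one expects a triangular vortex lattice, with quantum fluctuations of strength $1/\nu$. These fluctuations are unusually strong at long wavelengths. The Tkachenko mode disperses quadratically, and the Bogoliubov depletion grows as $\ln N_{\rm v}$ [4,5]. One therefore cannot assume a condensate when $N_{\rm v}\to\infty$ at fixed $\nu$.

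Kwasigroch and Cooper [1] calculated the Bogoliubov energy, and estimated the effect of quasiparticle interactions by optimising a paired wavefunction for up to 90 vortices. They argued that the quartic terms are negligible only for $N_{\rm v}\ll\nu$. Li, Feng and Li [6] had examined the two-loop diagrams and found that their infrared divergences cancel in the free energy. Neither calculation bounds the exact energy from below.

On the rigorous side, Lieb, Seiringer and Yngvason [7] showed that mean-field theory gives the leading energy of a trapped gas as $\nu\to\infty$. The sharp Gaussian minorants of Ref. [8] have since led to proofs that the triangular lattice minimises the mean-field energy [9,10], and to crystallisation results for the Gross–Pitaevskii field [11]. Certified numerical lower bounds are available at individual fillings in the quantum Hall regime [12].

In this paper we prove that the exact ground-state energy, divided by $g_0N^2/2\mathcal A$ with $g_0$ the coupling and $\mathcal A$ the area, satisfies

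$$
e(\nu)=\beta+\frac{\gamma_1}{\nu}+\frac{\gamma_2}{\nu^2}+o(\nu^{-2}),\qquad \nu\to\infty, \tag{1}
$$

**with the thermodynamic limit taken first.** Here $\beta\simeq1.1596$ and $\gamma_1\simeq-0.5036$ are the mean-field and Bogoliubov values quoted in Ref. [1]. The coefficient $\gamma_2$ is the two-loop expression (15). The diagrams themselves are not new [6]. Our result is that they give the exact energy, and the main step is the lower bound at order $\nu^{-2}$. We obtain it by describing the fluctuations in frames that move with the vortices.

Section II introduces the model and writes its energy as a sum of squares. Section III collects what we need from Bogoliubov theory. In Sec. IV we construct the variational states, and in Sec. V we show that no state does better. Section VI is a summary. The appendices prove the facts that we use about classical fields.

## II. Theoretical Model

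We consider $N$ bosons with contact interactions in the LLL of a torus with $M=N_{\rm v}$ flux quanta, and set the magnetic length to one. The periods belong to the triangular lattice $\Lambda$ of cell area $2\pi$. The reciprocal vectors are denoted by $G$, and the shortest have $G_1^2=4\pi/\sqrt3$.

In the thermodynamic limit the shortest period tends to infinity at fixed $\nu$. Equation (1) is claimed for both the upper and the lower limit. Since this limit is taken first, we omit sums over periodic images. Spatial integrals use the measure $d^2x/2\pi$, and "av" is an average over the torus or the Brillouin zone. The notation $a\lesssim b$ means $a\le Cb$ with $C$ independent of $\nu$ and $M$.

Let $\psi_0$ be the mean-field lattice, with zeros on $\Lambda$, ${\rm av}|\psi_0|^2=1$ and ${\rm av}|\psi_0|^4=\beta$. Magnetic translations, rotations and constant phases generate a group $\mathcal G$. The subgroup $\mathcal G_0$ fixing $\psi_0$ is generated by the lattice translations $\sigma_j$ and a $60^\circ$ rotation. The four zero modes span the tangent space $\mathcal Z$ of the orbit $\mathcal G\psi_0$.

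We put $h=1/(\nu+1)$ and $\lambda=\sqrt h$, and scale the LLL field so that $[\hat\psi(x),\hat\psi^\dagger(x)]=h$. Every state $\Psi$ defines a probability distribution $|\langle\psi|\Psi\rangle|^2$ on classical LLL fields, the Husimi distribution. Its averages $\mathbb E$ are antinormally ordered expectation values, so

$$
\mathbb E\,{\rm av}|\psi|^2=1,\qquad \mathbb E\,{\rm av}|\psi|^4=h^2(\nu^2e+4\nu+2). \tag{2}
$$

Let $T_q=e^{iq\cdot\mathbf R}$, where $\mathbf R$ is the guiding centre, and let $A(q)={\rm av}(\bar\psi\,T_q\psi)$. Then ${\rm av}|\psi|^4=\sum_qe^{-q^2/2}|A(q)|^2$. The measure $\sum_q|A(q)|^2\delta_q$ is invariant under the Fourier transform $\tilde u(q)=(2\pi)^{-1}\int u(q')e^{iq\times q'}d^2q'$ [10,13].

We use one computer-assisted result, which we have not re-verified. There are a real radial Schwartz function $f_0$, a set $\mathcal I$ of positive integers, and constants $c_1,c_2>0$ such that

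$$
\begin{gathered}
f_0(G)=e^{-G^2/2},\qquad \tilde f_0(G)=0\qquad(G\ne0),\\
\min\{e^{-q^2/2}-f_0(q),\ \tilde f_0(q)\}\ge c_1e^{-c_2q^2}\,{\rm dist}(q^2/G_1^2,\mathcal I)^2 .
\end{gathered} \tag{3}
$$

The function is constructed in Ref. [8], Theorem 1.2. The strict inequality is Proposition 4.3 of Ref. [10], where it is deduced from the estimates of Ref. [8].

As in Refs. [9,10], self-duality lets us replace the Gaussian by $w=e^{-q^2/2}-f_0+\tilde f_0\ge0$. This function vanishes at every $G\neq0$, and Poisson summation gives $w(0)=\beta$. All its zeros are quadratic and lie on circles with $q^2/G_1^2$ an integer.

Bony's theorem [14] states that a nonnegative $C^{2\kappa}$ function on an open interval is a sum of two squares of $C^\kappa$ functions. We apply it to $w$ as a function of $(1+q^2)^{-1}$, continued by zero to negative arguments. This gives $w=|\varphi|^2$, where $\varphi$ is radial and $\mathbb R^2$-valued, has simple zeros, and decays rapidly with its derivatives. Here and below, "rapid" decay is a power law whose exponent can be made as large as we wish by increasing $\kappa$. One value of $\kappa$ serves for all our estimates.

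Now define

$$
Y(x)=\sum_q\varphi(q)A(q)e^{-iq\cdot x}-\varphi(0). \tag{4}
$$

Apart from the constant, $Y(x)$ is a sesquilinear form in $\psi$ whose kernel decays rapidly away from $x$. It is thus defined for polynomially bounded fields on the plane. It is covariant under $\mathcal G$ and vanishes on $\mathcal G\psi_0$. Since ${\rm av}|\psi|^4={\rm av}|Y|^2+2\beta\,{\rm av}|\psi|^2-\beta$, the quantum problem is to minimise

$$
U\equiv\mathbb E\,{\rm av}|Y|^2=h^2(\nu^2e+4\nu+2)-\beta . \tag{5}
$$

We measure fields and local energies by

$$
\|\zeta\|_n=\sup_x\frac{|\zeta(x)|}{(1+|x|)^n},\qquad 
\mathcal E_L(x)=\int\frac{|Y(x')|^2\,dx'}{(1+|x'-x|^2/L^2)^2}. \tag{6}
$$

**Lemma 1.** *Every bounded LLL field obeys $|\psi(x)|^2\lesssim1+\mathcal E_1(x)^{1/2}$. There is a $g\in\mathcal G$, moving the origin a bounded distance, with $\|g^{-1}\psi-\psi_0\|_5^2\lesssim\mathcal E_1(0)$.*

The proof is in Appendices B and C.

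## III. Bogoliubov Approximation

Write $\hat\psi=\psi_0+\lambda\delta$, with $\delta=M^{-1/2}\sum_k\psi_kb_k$ and Bloch states $\psi_k=T_k\psi_0$. Then, exactly,

$$
\mathcal H\equiv{\rm av}\big[\hat\psi^{\dagger2}\hat\psi^2-2\beta(\hat\psi^\dagger\hat\psi-1)\big]=\beta+hH_2+\lambda^3H_3+h^2H_4, \tag{7}
$$

where

$$
\begin{gathered}
H_2=\frac2M\sum_k\Big[\xi_kb_k^\dagger b_k+\tfrac12(\Delta_kb_kb_{-k}+{\rm h.c.})\Big],\\
H_3=2\,{\rm av}(\bar\psi_0\delta^\dagger\delta\delta+{\rm h.c.}),\qquad H_4={\rm av}\,\delta^{\dagger2}\delta^2 .
\end{gathered} \tag{8}
$$

The coefficients, the spectrum and the zero-point energy are those of Refs. [1,4]:

$$
\begin{gathered}
\xi_k=2\,{\rm av}|\psi_0\psi_k|^2-\beta,\qquad \Delta_k={\rm av}\,\bar\psi_0^2\psi_k\psi_{-k},\\
\omega_k=(\xi_k^2-|\Delta_k|^2)^{1/2},\qquad\gamma_1={\rm av}_k(\omega_k-\xi_k).
\end{gathered} \tag{9}
$$

Let $\mathcal L$ be the linearisation of $Y$ at $\psi_0$. For $\zeta=\sum z_k\psi_k$, the Bloch component of $\mathcal L\zeta$ with momentum $k$ is $D_+(k)z_k+D_-(k)\bar z_{-k}$. The entries of these vectors are labelled by $G$. Up to a phase common to $D_+$ and $D_-$, they are

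$$
D_\pm(k)_G=\varphi(G-k)\,e^{\pm iG\times k/2}. \tag{10}
$$

Comparison with Eq. (8) gives $|D_\pm|^2=\xi_k$ and $(D_-,D_+)=\Delta_k$. The commutator matrix of the linearised field is

$$
C(k)=D_+D_+^\dagger-D_-D_-^\dagger=\omega_k(P_+-P_-). \tag{11}
$$

Here $P_\pm$ are rank-one projectors. We write $e_+$ for a unit vector in the range of $P_+$, and $P_0=1-P_+-P_-$. The $P_+$ component of the field is $\sqrt{\omega_k}\,e_+\alpha_k$, where $\alpha_k$ annihilates a quasiparticle.

Since ${\rm av}_k\,\xi_k=2-\beta$, the first two terms of Eq. (1) correspond to $U=hU_1+O(h^2)$, with $U_1={\rm av}_k(\xi_k+\omega_k)$.

**Lemma 2.** *(i) $\omega_k>0$ for $k\ne0$. Near $k=0$, $\omega_k\asymp k^2$ and $D_+-D_-=O(k^2)$. (ii) If $\zeta$ grows polynomially, and $\mathcal L\zeta$ is invariant under $\mathcal G_0$ and has zero mean, then $\zeta\in\mathcal Z$.*

This is proved in Appendix A.

## IV. Beyond the Bogoliubov Approximation

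Replace $\xi_k$ by $\xi_k+\varepsilon$ in $H_2$, and let $\Omega_\varepsilon$ be the resulting vacuum. In this section $\omega_k$ and $\alpha_k$ refer to this regularised problem. Write $\delta=M^{-1/2}\sum_k(u_k\alpha_k+v_k\alpha_k^\dagger)$, and define

$$
n(x)={\rm av}_k|v_k|^2,\qquad m(x)={\rm av}_k\,u_kv_k,\qquad \bar n={\rm av}\,n .
$$

We shall dress $\Omega_\varepsilon$ with non-Gaussian correlations. Following the usual treatment of quasicondensates [15], we use density and phase variables.

Choose two inequivalent points $x_1,x_2$ at which $\psi_0\neq0$. Each $\psi_k$ has one zero per cell, so the vector $(\psi_k(x_1),\psi_k(x_2))$ never vanishes. Normalising it embeds the LLL isometrically as one band of a two-band lattice model, with an exponentially decaying kernel. The second band is auxiliary. It is empty in $\Omega_\varepsilon$ and is traced out at the end.

The image $c^0$ of $\psi_0$ has no zero entry. We can therefore write the lattice bosons as $\hat c_x=c^0_x[1+\lambda(p_x+i\theta_x)]$, with $p_x,\theta_x$ Hermitian. A polynomial in these variables is *shift-invariant* if it is unchanged by $\theta_x\to\theta_x+{\rm const}$. Our trial states are

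$$
\Psi_s=\mathcal U_{\rm pol}\,\mathcal U_s\,\Omega_\varepsilon,\qquad\varepsilon=h^2. \tag{12}
$$

Both unitaries are finite-depth circuits. Each gate is the exponential of a power of a real linear form in finitely many $p_x,\theta_x$, and so acts by an exact polynomial substitution.

The circuit $\mathcal U_{\rm pol}$ acts on single sites and is chosen so that

$$
\mathcal U_{\rm pol}^\dagger\,\hat c_x\,\mathcal U_{\rm pol}=c_x^0\,e^{i\lambda\theta_x}(1+2\lambda p_x)^{1/2}+O(\lambda^5). \tag{13}
$$

Such a circuit exists because the formal series on the right obeys the boson commutation relation. At each order the remaining discrepancy is a derivation of the Weyl algebra, hence a commutator with a Hermitian polynomial. Every such polynomial is a real combination of powers of linear forms.

The circuit $\mathcal U_s$ equals $\exp(i\lambda s)$ to first order. Here $s$ is a real combination of cubes of finitely many shift-invariant forms, summed over lattice translations. We also include in $\mathcal U_s$ a uniform displacement of $p_x$, of order $\lambda$, which fixes the mean density.

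These states have three useful properties. We write $\ell_h$ for an unspecified fixed power of $\ln(1/h)$.

(a) The amplitude of $\alpha_k^\dagger$ in $p_x$ or $\theta_x$ is $O((k^4+\varepsilon)^{-1/4})$, so every moment is $O(\ell_h)$. A shift-invariant form vanishes on the soft mode at $k=0$, and its amplitude is therefore bounded. Shift-invariant polynomials thus have expectation values and few-particle kernels that are bounded and converge as $\varepsilon\to0$.

(b) If an observable conserves particle number, its expansion after conjugation by the circuit is shift-invariant through order $\lambda^4$. Indeed, a shift of $\theta$ multiplies the series (13) by a constant phase, and $\mathcal U_s$ preserves shift invariance.

(c) The three-particle kernels of $s\Omega_\varepsilon$, at $\varepsilon=0$, are dense among symmetric square-integrable kernels. The amplitudes of shift-invariant forms uniformly approximate any continuous function supported away from $k=0$, and their products span a dense set.

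Let $s_{\rm tot}$ be the first-order generator of the whole circuit. The vector $is_{\rm tot}\Omega_\varepsilon$ has a three-particle part $\frac13M^{-1/2}\sum t_{123}\,\alpha_1^\dagger\alpha_2^\dagger\alpha_3^\dagger\Omega_\varepsilon$, with $t$ symmetric and $k_1+k_2+k_3\equiv0$. It also has a one-particle part at $k=0$, which displaces $\delta$ by $\lambda a\psi_0$ and by an irrelevant phase. The condition ${\rm av}\langle\hat\psi^\dagger\hat\psi\rangle=1-h$ gives $2a=-1-\bar n+O(\lambda\ell_h)$.

Odd orders in $\langle\mathcal H\rangle$ vanish. The coefficient of $h$ is $\gamma_1+O(\varepsilon\ell_h)$. Second-order generators contribute only $O(\varepsilon\ell_h)$, because $\Omega_\varepsilon$ is an eigenstate of the regularised $H_2$. Up to such errors, the coefficient of $h^2$ is

$$
{\rm av}(2n^2+|m|^2)+4\beta a^2+2a(\gamma_1+2\beta\bar n)+\tfrac43\,{\rm av}_{k_1k_2}\big[\omega_{123}|t|^2+2\,{\rm Re}\,\bar\Gamma t\big].
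$$

Here $\omega_{123}=\omega_1+\omega_2+\omega_3$, and

$$
\Gamma_{123}=\sum_{\rm cyclic}{\rm av}\big(\bar\psi_0\bar u_1v_2v_3+\psi_0v_1\bar u_2\bar u_3\big). \tag{14}
$$

Auxiliary particles have $\omega=0$ and do not enter $\Gamma$. Define

$$
\boxed{\ \gamma_2=\lim_{\varepsilon\to0}\Big\{{\rm av}(2n^2+|m|^2)-\beta\bar n^2-\gamma_1\bar n-\frac43\,{\rm av}_{k_1k_2}\frac{|\Gamma_{123}|^2}{\omega_{123}}\Big\}\ } \tag{15}
$$

and let $\gamma_2(\varepsilon)$ denote the expression in braces. We insert $a$, complete the square, and use $\langle\mathcal H\rangle=h^2\nu^2e_s+2\beta h$. The energy $e_s$ of the trial state then obeys

$$
\nu^2\Big(e_s-\beta-\frac{\gamma_1}\nu\Big)=\gamma_2(\varepsilon)+\frac43\,{\rm av}_{k_1k_2}\frac{|\Gamma+\omega_{123}t|^2}{\omega_{123}}+o(1). \tag{16}
$$

The left side converges, by (a) and (b). To treat the last term, add to $\mathcal H$ the number-conserving term that gives auxiliary particles $\omega=1$. This can only increase that term, and the left side still converges.

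Now $\Gamma+\omega_{123}t$ is the three-particle kernel of the $\lambda^3$ coefficient, up to a regulator term of mean square $O(\varepsilon^2\ell_h)$. It is bounded and convergent by (a) and (b). Also $1/\omega_{123}\lesssim\min\{(k_1^2+k_2^2)^{-1},\varepsilon^{-1/2}\}$. The last term therefore converges by dominated convergence, and by (c) its limit can be made arbitrarily small. Hence the limit (15) exists, and it is the infimum over $s$ of the limit of Eq. (16).

Finally, the particle number in $\Psi_s$ has variance $O(M)$ at fixed $h$. We choose its mean to be $N+M^{2/3}$, so that it exceeds $N$ with probability tending to one. The ground-state energy is nondecreasing in $N$, because the pair interaction is positive. This proves the upper bound in Eq. (1).

## V. Comparison with the Exact Ground State

We call a sequence of states with $h\to0$ *admissible* if $\mathbb E\,{\rm av}|\psi|^2=1$ and $U\le hU_1+O(h^2)$. The trial states are admissible, and therefore so are the ground states. A quantity is *universal* if it has the same limit along all admissible sequences. We shall write $U$ as a universal part plus positive terms, and show that the trial states minimise those terms.

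### A. A positivity inequality

In orthonormal coordinates $z_\alpha$ for $\psi$, the amplitude $\Phi=\langle\psi|\Psi\rangle$ is $e^{-|z|^2/2h}$ times an antiholomorphic function. The operators $B_\alpha=\lambda(\partial_\alpha+\bar z_\alpha/2h)$, with $\partial_\alpha=\partial/\partial z_\alpha$, obey boson commutation relations. They satisfy $B_\alpha(f\Phi)=\lambda(\partial_\alpha f)\Phi$. For $\mathcal N=\sum B_\alpha^\dagger B_\alpha$ we have

$$
\tfrac14(\mathcal N-1)^2(\mathcal N-2)^2=1-\mathcal N+\tfrac12{:}\mathcal N^2{:}+\tfrac14{:}\mathcal N^4{:}\,.
$$

It follows that the form

$$
\mathfrak B(f,f')=\mathbb E\Big[(f,f')-h(\partial f,\partial f')+\tfrac{h^2}2(\partial^2f,\partial^2f')+\tfrac{h^4}4(\partial^4f,\partial^4f')\Big] \tag{17}
$$

is positive semidefinite, in any state, pure or mixed. The inner products are summed over all indices.

The proof uses only integration by parts. It therefore also applies to compactly supported functions on any manifold that covers an open set of fields. If $f,f'$ are polynomials of degree at most two, then $\mathfrak B(f,f')=\langle\hat f\Psi|\hat f'\Psi\rangle$, where $\hat f$ is the antinormally ordered operator.

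### B. Frames that move with the vortices

Fix a smooth radial bump function $\chi\ge0$ whose translates by $\Lambda$ cover the plane, and a small $\delta_0>0$. We call $g\in\mathcal G$ a *frame* of $\psi$ if $\zeta=g^{-1}\psi-\psi_0$ satisfies

$$
\|\zeta\|_5<\delta_0,\qquad {\rm Re}\int\chi\,\bar z\,\zeta=0\quad\text{for all }z\in\mathcal Z .
$$

The frame is located at $x_g=g0$.

Wherever $\mathcal E_1$ is small, Lemma 1 and the implicit function theorem describe the frames completely. They are isolated and depend smoothly on $\psi$. There are six per vortex, related by exact $60^\circ$ rotations, and each has $\|\zeta\|_5^2\lesssim\mathcal E_1(x_g)$. For each nearest-neighbour vector $j$ there is a unique frame $\tau^jg$ close to $g\sigma_j$. By uniqueness these steps commute.

We use the scales

$$
k_0=h^{0.3},\qquad R=h^{-0.4},\qquad L=h^{-0.45}.
$$

Moving $x$ by $10L$ changes $\mathcal E_L(x)$ by at most a constant factor $c$. Fix a small $\eta$. A frame is *good* if $\mathcal E_L(x_g)\le\eta/2c$, and *marginal* if $\eta/2c<\mathcal E_L(x_g)\le c\eta$.

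From either kind of frame the steps can be iterated to define $\tau^jg$ for $|j|\le5L$. The piecewise linear map $j\mapsto x_{\tau^jg}$ is locally close to an isometry, so it is bi-Lipschitz for $|j|\le L$ [16]. We write $F_j=F\circ\tau^j$, and cut off all sums over $j$ at a multiple of $R$.

The average over frames is $\mathbb E_*F=(6M)^{-1}\mathbb E\sum_gF(\psi,g)$. It is unchanged by $F\to F_j$. From now on $\mathfrak B$ is defined with $\mathbb E_*$, and it remains positive by Sec. V A. Functions that contain no cutoff are averaged over good frames only.

We divide the energy among the frames by setting

$$
W(x)=\chi_g(x)\,Y(gx),\qquad \chi_g(x)=\chi(x)\Big[\tfrac16\sum_{g'}\chi(g'^{-1}gx)^2\Big]^{-1/2}. \tag{18}
$$

Thus $W$ takes values in a real Hilbert space $\mathfrak h$ of functions on a disc. Let $\chi_0$ be the value of $\chi_g$ for $\psi_0$. Multiplication by $\chi_0$ is an isometry on Bloch waves, so we may regard $D_\pm(k)$ as vectors in the complexification of $\mathfrak h$.

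Let $\Theta$ be a smooth function of $\mathcal E_L(x_g)$ that equals one below $\eta/2$ and zero above $\eta$. Put $V=\Theta W$ and $U_>(\eta)=\mathbb E\,{\rm av}\big(|Y|^2\,1_{\mathcal E_L>\eta}\big)$. Then

$$
U_>(c\eta)\le U-\mathbb E_*|V|^2\le U_>(\eta/2c). \tag{19}
$$

The derivatives of $W$ have kernels that decay rapidly away from $x_g$. On the support of $\Theta$, Lemma 1 gives $|\psi(x)|\lesssim1+|x-x_g|/L$. Hence $|\partial\mathcal E_L|\lesssim1$, while the higher derivatives of $\mathcal E_L$ have norm $O(L)$. Since $\lambda L\le1$,

$$
\lambda^{r-1}|\partial^rV|\lesssim1,\qquad1\le r\le4. \tag{20}
$$

We also need the size of the region where $\mathcal E_L>\eta/2c$. Divide the plane into squares of side $L$. For a large constant $c'$, the squares that contain a point with $\mathcal E_L\le\eta/c'$ contribute at most $\eta/4c$ to any $\mathcal E_L(x)$. We apply Chebyshev's inequality to the contribution of the other squares. The area fraction of the region, and the density of marginal frames, are then $O(\rho)$, where

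$$
\rho=L^2U_>(\eta/c'). \tag{21}
$$

By the Cauchy–Schwarz inequality, this region also contributes $O(\rho)$ to $\mathbb E\,{\rm av}|Y|$.

Call a function on good frames *regular* if

$$
F=F^0+F^1(\zeta)+F^2(\zeta)+o(\|\zeta\|_5^2),\qquad |F-F^0-F^1(\zeta)|\lesssim\|\zeta\|_5^2,
$$

where $F^1$ and $F^2$ are linear and quadratic forms with rapidly decaying kernels. The function $W$ and its derivatives are regular. So is $\zeta_j$ for a nearest neighbour $j$, if its values are measured in a weaker norm $\|\cdot\|_n$.

Sums $\sum_j(\partial^rW,S_j\partial^rW_j)$ with $r\ge1$ and bounded $S_j$ are also regular, and so are sums $\sum_j(a_j,W_j)$ with rapidly decaying $a_j$. In both cases the $j$th term decays rapidly in $j$. If $\|\zeta\|_5\ll|j|^{-8}$, the frame $\tau^jg$ is close to $g\sigma_j$, and Taylor's theorem applies with rapidly decaying coefficients. Otherwise the rapid decay alone bounds the remainder, since $1\lesssim|j|^{16}\|\zeta\|_5^2$.

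**Lemma 3.** *In an admissible sequence, every regular function has $\mathbb E_*F=F^0+O(h+\rho)$.*

*Proof.* Quadratic terms are $O(h)$, because $\mathbb E_*\|\zeta\|_5^2\lesssim U$. It remains to treat $\mathbb E_*1$ and $\mu=\mathbb E_*\zeta$. The field $\mu$ is invariant under $60^\circ$ rotations. Up to $O(\rho)$ we have

$$
\mathbb E_*\zeta_j=\mathbb E_*\zeta,\qquad \mathbb E_*\!\int\chi_gW=\mathbb E\,{\rm av}\,Y=0,\qquad\mathbb E_*\!\int\chi_g^2=1, \tag{22}
$$

for nearest neighbours $j$. Expanding the first two relations gives

$$
\sigma_j^{-1}\mu-\mu\in\mathcal Z+O(h+\rho),\qquad\int\chi_0^2\,\mathcal L\mu=O(h+\rho).
$$

Summing the first of these along paths bounds some norm $\|\mu\|_n$ by the supremum of $|\mu|$ on a fixed disc, plus the errors.

Suppose $\|\mu\|_n$ were not bounded by a multiple of the errors. Normalising and passing to a locally uniform limit would give a nonzero solution of the homogeneous equations that is orthogonal to $\mathcal Z$. Lemma 2(ii) excludes this. Thus $\mu=O(h+\rho)$, and the third relation in Eq. (22) gives $\mathbb E_*1=1+O(h+\rho)$. ∎

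### C. Subtraction of the zero-point energy

Let $\vartheta(k)$ be radial near $k=0$, equal to zero for $|k|<k_0$ and to one for $|k|>2k_0$, with $\sqrt{1\pm\vartheta}$ smooth on the scale $k_0$. Define

$$
K(k)=P_0+\sqrt{1+\vartheta}\,P_++\sqrt{1-\vartheta}\,P_-,\qquad S=K^\dagger K=1+\vartheta\,C/\omega . \tag{23}
$$

By Lemma 2(i), derivatives of $C/\omega$ of order $r$ are $O(|k|^{-r})$. A dyadic decomposition gives $\sum_j\|K_j\|\lesssim\ln(1/h)$ for the Fourier coefficients. It also shows that truncation at $|j|=R$ costs $O(h^3)$, since $k_0R=h^{-0.1}$. Put

$$
f=\sum_jK_jV_j,\qquad X=\mathfrak B(f,f)=\sum_j\mathfrak B(V,S_jV_j)\ge0 .
$$

We evaluate the terms of Eq. (17) in turn.

* The kernel of $S-1$ is purely imaginary, because $C$ is a commutator of real fields. Since $V$ is real, the term without derivatives is $\mathbb E_*|V|^2+O(h^3)$.
* In the terms with derivatives, marginal frames contribute $O(h\rho\ell_h)$, by Eq. (20).
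* On good frames these terms are regular functions. Their Taylor coefficients converge as $h\to0$, because the $S_j$ are bounded and converge.

The first-derivative term has the constant part

$$
{\rm av}_k\,{\rm Tr}(SD_+D_+^\dagger)={\rm av}_k(\xi+\vartheta\omega)=U_1-O(k_0^4).
$$

Since $hk_0^4=o(h^2)$, Lemma 3 yields

$$
X+\big(U-\mathbb E_*|V|^2\big)=U-hU_1+O(h^2)+O(h\rho\ell_h). \tag{24}
$$

Now $hL^2=h^{0.1}$. Equations (19) and (24) therefore give $U_>(c\eta)\lesssim h^2+h^{0.05}U_>(\eta/c')$ for every small fixed $\eta$. We start from $U_>\le U\lesssim h$ and use this inequality twenty times, obtaining

$$
U_>(\eta)\lesssim h^2,\qquad\rho\lesssim h^{1.1},\qquad X\lesssim h^2 . \tag{25}
$$

Marginal frames are now negligible in any average needed to accuracy $o(h)$.

### D. Gaussian fluctuations

For a kernel $a$, write $f_a=\sum_j(a_j,V_j)$ and $y_a=f_a/\lambda$. Let $a$ be real and of finite range. Then $f_a={\rm Re}\,f_{Sa}+O(h^3)$. Moreover $f_{Sa}$ is a combination of translates of $f$ with coefficients $Ka$, so $\mathfrak B(f_{Sa},f_{Sa})\lesssim h^2\ell_h$.

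Let $F$ be $\Theta$ times a real function of finitely many real variables $y_{b_i}$, bounded together with its derivatives. Equation (20) gives $\mathfrak B(F,F)\lesssim1$. The Cauchy–Schwarz inequality then gives $\mathfrak B(F,f_{Sa})/\lambda\to0$. The real part of this statement is

$$
\mathbb E_*(Fy_a)-\sum_ic(b_i,a)\,\mathbb E_*\frac{\partial F}{\partial y_{b_i}}\to0, \tag{26}
$$

where $c(b,a)={\rm Re}\,{\rm av}_k\big(a,(1+C/\omega)D_+D_+^\dagger b\big)$. This is Stein's characterisation [17] of a centred Gaussian with covariance $c$.

The fields $y=\zeta/\lambda$ are tight in $\|\cdot\|_6$, since $\mathbb E_*\|y\|_5^2\lesssim1$. By Lemma 2(ii), $y$ is determined by $\mathcal Ly$. Hence $y$ converges in distribution to a universal Gaussian field. Taking the trial states as an example identifies it with the Husimi field of the Bogoliubov vacuum, modulo $\mathcal Z$.

In this limit the mean of $|W|^2/h$ is the trace of $c$, which is $U_1$. On the other hand, $\mathbb E_*|V|^2/h\le U/h\le U_1+O(h)$. No weight is lost in the limit, so $|V|^2/h$ is uniformly integrable. The same holds for $\|y\|_5^2$, because

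$$
\|\zeta\|_5^2\lesssim\mathcal E_1(x_g)\lesssim\sum_{|j|\le J}|V_j|^2+\text{(a tail of mean }O(h/J^2)).
$$

It follows that the quadratic terms in Eq. (22), divided by $h$, are universal. The stability estimate in Lemma 3 then shows that $\mu/h$ and $(\mathbb E_*1-1)/h$ are universal. Consequently *$(\mathbb E_*F-F^0)/h$ is universal for every regular $F$.* We can now sharpen Eq. (24) to

$$
U=hU_1+h^2c_*+X+\big(U-\mathbb E_*|V|^2\big)+o(h^2), \tag{27}
$$

with the same constant $c_*$ for every admissible sequence. We shall not need its value.

### E. Three-quasiparticle correlations

We first evaluate $X$ in the trial states. By property (a), the moments of $\psi-\psi_0$ scale as $\lambda\ell_h$, and those of $\mathcal E_L$ as $hL^2\ell_h$. Except with a probability smaller than any power of $h$, all frames are therefore good and close to elements of $\mathcal G_0$. In particular $U-\mathbb E_*|V|^2=o(h^2)$. Rotating a frame by $60^\circ$ rotates $f$, so one orientation suffices for calculating $X$.

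Replace $W$ by its Taylor polynomial of degree two. This changes $X^{1/2}$ by $O(\lambda^3\ell_h)$. After conjugation by the circuit, the corresponding operator is

$$
\lambda W^{(1)}+hW^{(2)}+O(\lambda^3\ell_h),
$$

with $W^{(2)}$ shift-invariant by (b). The first term contributes $h\,[{\rm av}_k(1-\vartheta)\omega+O(\varepsilon\ell_h)]=o(h^2)$ to $X$.

The vector $W^{(2)}\Omega_\varepsilon$ has a zero-particle part and a two-particle part with a bounded kernel. On the first, $K$ acts as $K(0)=1$. On the second it acts as $K(k_3)$, which tends to $K_\infty=P_0+\sqrt2P_+$. Hence $X/h^2\to|\Xi_0|^2+\|\Xi_s\|^2$, where $\Xi_0$ and $\Xi_s$ are the limiting zero- and two-particle parts.

The operator $W^{(2)}$ is the quadratic Taylor term of $W$ plus $i[W^{(1)},s_{\rm tot}]$. Since $P_+W^{(1)}=\sqrt\omega\,e_+\alpha$, we have, at nonzero momenta,

$$
\Xi_s(k_1,k_2)=\Xi_{\rm T}(k_1,k_2)+2\sqrt{\omega_3}\;e_+(k_3)\,t_{123}. \tag{28}
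$$

The Taylor contribution $\Xi_{\rm T}$ is independent of $s$, contains no auxiliary particles, and is invariant under $60^\circ$ rotations. The vector $\Xi_0$ is also rotation invariant, because the circuit adds to it only a multiple of $\chi_0\mathcal L\psi_0$. It therefore equals the universal limit of $\mathbb E_*V/h$.

Let $\mathcal T$ be the space of square-integrable functions $\sqrt{\omega_3}\,e_+t$ with $t$ symmetric. Let $\Xi_*$ be the component of $\Xi_s$ orthogonal to $\mathcal T$. The projection acts separately on each set of three momenta. Thus $\Xi_*$ is the pointwise projection of $\Xi_{\rm T}$, and it inherits the three properties just listed. Property (c) gives

$$
\inf_s\lim X/h^2=|\Xi_0|^2+\|\Xi_*\|^2. \tag{29}
$$

We now show that the right side is a lower bound for every admissible sequence. For any test function $Q$, positivity gives

$$
X/h^2\ge2\,{\rm Re}\,\mathfrak B(Q,f)/h-\mathfrak B(Q,Q). \tag{30}
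$$

We look for test functions for which both terms are universal. The choice $Q=\Theta\,\Xi_0$ is one, since $\mathfrak B(Q,f)=(\Xi_0,\mathbb E_*V)+o(h)$.

For the others, take rapidly decaying kernels $a,b,c$ whose Fourier transforms vanish near $k=0$. We require $P_-a=0$, and $b,c$ in the range of $P_+$. On functions of the variables $y_a,y_b,y_c$ and their conjugates, let $\delta_a$ be the constant-coefficient derivation that sends each variable $y$ to $\lambda\,\bar\partial y\cdot\partial f_a$, evaluated at $\psi_0$. Put $\mathcal D_a=y_a-\delta_a$.

In the Gaussian limit $y_b$ and $y_c$ represent annihilation operators. The function $F_{bc}=\overline{\mathcal D_by_c}$ represents the product of the two creation operators. Define

$$
Q(a;b,c)=\sum_j(K_\infty^{-1}a)_j\,(F_{bc})_{-j}.
$$

Then $\mathfrak B(Q,f)=\mathfrak B(F_{bc},f_a)+o(h)$. In the limit, $Q$ represents a two-particle vector whose overlap with a function $\Xi$ is a fixed multiple of

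$$
{\rm av}_{k_1k_2}\sqrt{\omega_1\omega_2}\;\bar b(k_1)\,\bar c(k_2)\,\big(K_\infty^{-1}a(k_3),\Xi(k_1,k_2)\big),
$$

where $b,c$ now denote components along $e_+$.

Consider the following two kinds of test function:

1. $Q(a;b,c)$, with $a$ in the range of $P_0$.
2. $Q(a;b,c)-Q(b;a,c)$, with $a$ in the range of $P_+$.

A function $\Xi$ with $P_-\Xi=0$ is orthogonal to all of them exactly when $P_0\Xi=0$ and $\sqrt{\omega_1\omega_2}\,(e_+,\Xi)$ is symmetric in the three momenta. This says that $\Xi\in\mathcal T$. Their closed span therefore contains $\Xi_*$.

To keep the test functions bounded, we insert $\Theta$ and a smooth cutoff $\chi_J$ restricting $|y_a|,|y_b|,|y_c|$ to be $O(J)$. We let $J\to\infty$ after $h\to0$.

For the first kind we use $\chi_JF_{bc}$. Here $f_a$ is regular with no constant or linear term, so $f_a/h$ converges to a quadratic form in $y$. Each term of $\mathfrak B(\chi_JF_{bc},f_a)/h$ converges to a Gaussian expectation, by uniform integrability. It is thus universal.

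For the second kind, take any bounded smooth $H$ of compact support in these variables. Expanding Eq. (17) gives

$$
\mathfrak B(\Theta\bar H,f_a)=\lambda\,\mathbb E_*\mathcal D_aH+h\cdot(\text{universal})+o(h).
$$

The terms of order $h$ are averages of a bounded function times an affine function of $y$. The commutator $[\mathcal D_a,\mathcal D_b]=\delta_by_a-\delta_ay_b$ is that of two annihilation operators, and vanishes. With $H=\chi_Jy_c$, the terms of order $\lambda$ therefore cancel identically in

$$
\mathfrak B(\Theta\,\overline{\mathcal D_bH},f_a)-\mathfrak B(\Theta\,\overline{\mathcal D_aH},f_b).
$$

This combination, divided by $h$, is universal. As $J\to\infty$ the cut-off functions converge to the stated polynomials in the Gaussian limit of $\mathfrak B$.

Let $Q$ be a finite combination of these two kinds. Since $\mathfrak B(Q,f)/h$ is universal, we may evaluate it in a trial state. There it tends to the average of $(Q,\Xi_s)$ over the six orientations, which is $(Q,\Xi_*)$. Also $\mathfrak B(Q,Q)\to\|Q\|^2$, and $Q$ is orthogonal to constants in the limit. We add $\Theta\,\Xi_0$ and let $Q$ approach $\Xi_*$ in Eq. (30). This gives

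$$
\liminf X/h^2\ge|\Xi_0|^2+\|\Xi_*\|^2. \tag{31}
$$

### F. Results

Equations (19), (27), (29) and (31) show that no admissible sequence has a smaller $h^2$ coefficient than the infimum over the trial states. Section IV evaluated that infimum. With Eq. (5), this proves our main result.

**Theorem.** *In the thermodynamic limit, the ground-state energy of LLL bosons with contact interactions obeys Eq. (1), with $\gamma_1$ given by Eq. (9) and $\gamma_2$ by the finite limit (15).*

Two consequences bear on Ref. [1]. First, the condition $N_{\rm v}\ll\nu$ is not needed for the energy. The relative error of Bogoliubov theory is $O(\nu^{-2})$ even when $N_{\rm v}/\nu\to\infty$.

Second, three-quasiparticle correlations are essential at the next order. A paired wavefunction has none, and so misses the last term of Eq. (15). Since $n=\bar n|\psi_0|^2+O(1)$ and $m=-\bar n\psi_0^2+O(1)$, the other terms sum to $2\beta\bar n^2+O(\bar n)$. This diverges as $\ln^2\varepsilon$. Only the last term cancels the divergence.

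The proof also gives information about the state. In the ground state the bounds are saturated, so Eqs. (19) and (27) imply $U_>(\eta)=o(h^2)$. We repeat the argument leading to Eq. (21) with $L=1$, and use Lemma 1. For any fixed tolerance, the mean fraction of the area on which the Husimi field is not locally a triangular lattice is then $o(\nu^{-2})$.

## VI. Summary

We have shown that the exact thermodynamic energy of the rapidly rotating Bose gas agrees with two-loop perturbation theory about the triangular vortex lattice, through relative order $\nu^{-2}$. The upper bound uses a circuit that adds phase nonlinearities and cubic correlations to the Bogoliubov vacuum. The lower bound uses a positivity inequality for the Husimi distribution, applied in frames attached to the vortices.

The result rests on the certificate (3). It is asymptotic, and gives no rate for the remainder and no melting point. We have not evaluated $\gamma_2$ numerically, and we have not proved long-range crystalline order.

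## Appendix A

Here we prove Lemma 2. Write $z_k=p_k+i\theta_k$, where $p$ and $\theta$ are now real classical fields. By Eq. (10), the $G$ component of $\mathcal L\zeta$ is

$$
2\varphi(G-k)\big[p_k\cos(G\times k/2)-\theta_k\sin(G\times k/2)\big]. \tag{A1}
$$

The Gram determinant of the coefficient vectors of $p_k$ and $\theta_k$ is $4\omega_k^2$. Near $k=0$, the $G=0$ entry of the first vector is nonzero and that of the second vanishes. The second vector is $O(k^2)$, because $\varphi(G)=0$. Its squared norm is at least a multiple of $\sum_{|G|=G_1}(G\cdot k)^2(G\times k)^2\propto k^4$, because the zeros are simple. This gives the claims at small $k$.

Suppose $\omega_k=0$ for some $k$ that is not a reciprocal vector. The nontrivial character $e^{iG\times k}$ is then constant on the set where $w(G-k)>0$. Hence $|G-k|^2/G_1^2$ is an integer for all $G$ outside one coset of its kernel.

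If the kernel has index two, $2k$ is a reciprocal vector and each such number is an odd multiple of $1/4$, a contradiction. If the index is larger, every reciprocal vector is a difference of two vectors outside the coset. Then $2k\cdot G/G_1^2$ is an integer for all $G$, and so is $k^2/G_1^2$. The first condition places $k$ in one of three classes modulo the reciprocal lattice. The two nontrivial classes have $k^2/G_1^2\equiv1/3\pmod 1$, again a contradiction.

For (ii), periodicity of $\mathcal L\zeta$ and part (i) show that the distribution $z_k$ is supported at $k=0$. Thus $\zeta=(p+i\theta)(\mathbf R)\psi_0$, with $p,\theta$ real polynomials. The $G=0$ component of Eq. (A1) and the zero mean give $p=0$.

On the first shell, Eq. (A1) says that $(k^2-2G\cdot k)(G\times k)\theta_k$ is a multiple of $\delta(k)$. Adding the equations for $\pm G$ shows that the traceless part of the Hessian of $\theta$ is constant. So $\theta$ is a harmonic quadratic plus a combination of $1,R_1,R_2,|\mathbf R|^2$, and the latter gives an element of $\mathcal Z$. The map $\mathcal L$ is injective on harmonic quadratics, and no nonzero one is invariant under a $60^\circ$ rotation. Hence $\zeta\in\mathcal Z$.

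## Appendix B

Here we show that a bounded LLL field on the plane with $Y\equiv0$ belongs to $\mathcal G\psi_0$. For periodic fields this follows from Ref. [10], which also combines the integer shells with the purity of the state.

Now $A(q)$ is a tempered distribution. Since $\varphi$ has simple zeros on integer shells, $A$ equals $\delta(q)$ near the origin and $e^{i\sqrt3q^2/2}A=A$. Let $\mathcal F(p,q)=A(p/2+q)A(p/2-q)$. Exchange of the two factors in $\psi\otimes\psi$ is the parity operator of the relative guiding centre. This gives Sussman's identity [18],

$$
\mathcal F(p,q)=\frac1{2\pi}\int\mathcal F(p,q')\,e^{iq\times q'}d^2q'. \tag{B1}
$$

The distribution $\mathcal F$ is unchanged by multiplication by $\exp(i\sqrt3|p/2\pm q|^2/2)$, and hence by their ratio $e^{i\sqrt3p\cdot q}$. By Eq. (B1) it is invariant under $q\to q\pm\sqrt3\,\hat z\times p$. It is therefore also unchanged by the translated multipliers, and so by $\exp(\pm3i\,p\times q+3\sqrt3\,ip^2/2)$. Any two points $q_1,q_2$ in the support of $A$ consequently obey

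$$
6|q_1+q_2|^2\in G_1^2\,\mathbb Z,\qquad 6\,q_1\times q_2\in2\pi\mathbb Z. \tag{B2}
$$

Their inner products lie in $G_1^2\mathbb Z/12$, so the support is contained in a lattice. Since $|\psi|^2$ is bounded, $A$ is a sum of point masses $A(q)$. Each is the mean of $\bar\psi T_q\psi$, so $|A(q)|\le1$.

The series $\sum_q|A(q)|^2\exp(2\pi izq^2/G_1^2)$ has period one in $z$. By Eq. (B1) at $p=0$, it is multiplied by $-i\sqrt3z$ under $z\to-1/3z$. Its square is thus a modular form of weight two for $\Gamma_0(3)$. That space is one-dimensional, so the series is the theta series of the triangular lattice. In particular the first shell carries total weight six.

By Eq. (B2), the angle between two points on that shell has cosine $r/12$ and sine $\sqrt3r'/12$, with $r,r'$ integers. The equation $r^2+3r'^2=144$ forces the angle to be a multiple of $60^\circ$. There are therefore exactly six points, each with $|A(q)|=1$.

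For each of them, $|T_q\psi-A(q)\psi|^2$ is periodic with zero mean, and so vanishes. Thus $\psi$ is a joint eigenfunction of the translations of a triangular lattice with unit flux, and ${\rm av}|\psi|^2=1$. It lies in $\mathcal G\psi_0$.

## Appendix C

Here we prove Lemma 1 by a standard blow-up argument. Take a nonnegative Schwartz function, positive at the origin, whose Fourier transform is supported in a small disc where $\varphi\ne0$. Its convolution with $|\psi|^2$ is a constant plus the convolution of $Y$ with a rapidly decaying kernel. The mean-value inequality for LLL functions gives the first claim.

Let $d(x)=\inf_g\sup_{|x'-x|\le3}|\psi-g\psi_0|(x')$. If $\mathcal E_1(0)\to0$ along a sequence of fields, the first claim provides a locally uniform limit along a subsequence. This limit is bounded and has $Y\equiv0$. By Appendix B, $d(0)\to0$.

The orbit $\mathcal G\psi_0$ is a compact manifold, embedded by restriction to any disc, and its tangent vectors grow at most quadratically. If two of its elements differ by $\epsilon$ on a unit disc, they therefore differ by $O(\epsilon(1+r)^2)$ at distance $r$. Joining the origin to $x$ by unit steps gives

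$$
\inf_g\|\psi-g\psi_0\|_5\lesssim d_*\equiv\sup_x\frac{d(x)}{(1+|x|)^2}. \tag{C1}
$$

It remains to show that $d_*^2\lesssim\mathcal E_1(0)$. Suppose this fails along a sequence, and move the origin to a point where the supremum is attained within a factor of two. Since $\mathcal E_1(x)\lesssim(1+|x|)^4\mathcal E_1(0)$, in the new coordinates

$$
d(x)\lesssim d(0)(1+|x|)^2,\qquad\mathcal E_1(0)=o(d(0)^2).
$$

The first claim of the lemma shows that $d(0)$ is bounded. Hence $\mathcal E_1(0)\to0$, and so $d(0)\to0$.

By Eq. (C1), the fields $(g^{-1}\psi-\psi_0)/d(0)$ are bounded in $\|\cdot\|_5$ for suitable $g$. A subsequence converges locally uniformly to a field $\zeta$ with $\mathcal L\zeta=0$. Lemma 2(ii) gives $\zeta\in\mathcal Z$. Moving $g$ in this direction approximates $\psi$ near the origin with error $o(d(0))$, which contradicts the definition of $d(0)$.

## References

1. M. P. Kwasigroch and N. R. Cooper, *Quantum fluctuations of vortex lattices in ultracold gases*, arXiv:1211.0245.
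2. N. R. Cooper, Adv. Phys. **57**, 539 (2008).
3. N. R. Cooper, N. K. Wilkin and J. M. F. Gunn, Phys. Rev. Lett. **87**, 120405 (2001).
4. J. Sinova, C. B. Hanna and A. H. MacDonald, Phys. Rev. Lett. **89**, 030403 (2002).
5. S. I. Matveenko and G. V. Shlyapnikov, Phys. Rev. A **83**, 033604 (2011).
6. Q. Li, B. Feng and D. Li, *Quantum fluctuations of vortex-lattice state in ultrafast rotating Bose gas*, arXiv:1101.2747.
7. E. H. Lieb, R. Seiringer and J. Yngvason, *The yrast line of a rapidly rotating Bose gas: Gross–Pitaevskii regime*, arXiv:0904.1750.
8. OpenAI, *An atomic certificate for triangular-lattice universal optimality*, preprint (26 September 2026), github.com/openai/math.
9. G. Di Fratta and V. V. Slastikov, arXiv:2611.17543.
10. Q. Cheng, *The Abrikosov ratio in the lowest Landau level: sharp values, rigidity, and stability*, arXiv:2612.12459.
11. G. Di Fratta and V. V. Slastikov, arXiv:2612.25476.
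12. Q. Gao and T. Wang, arXiv:2610.21317.
13. F. D. M. Haldane, arXiv:1112.0990.
14. J.-M. Bony, Bull. Soc. Math. France **133**, 619 (2005), Théorème 1.
15. C. Mora and Y. Castin, Phys. Rev. A **67**, 053615 (2003).
16. F. John, Commun. Pure Appl. Math. **21**, 77 (1968).
17. C. Stein, Ann. Statist. **9**, 1135 (1981).
18. S. M. Sussman, IRE Trans. Inf. Theory **8**, 246 (1962).
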